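\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\head}[1]{\vskip .3in\noindent{\Large #1}\par\nobreak\medskip}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title[THE CONVERSE OF THE ANDREOTTI--GRAUERT THEOREM]
{COHOMOLOGICALLY $q$-COMPLETE DOMAINS\\ WHICH ARE NOT $q$-COMPLETE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\begin{quote}
Andreotti and Grauert proved in 1962 that on a $q$-complete complex $n$-manifold the cohomology of every coherent sheaf vanishes in degrees $\geq q$. We show that the converse is false for every $q$ with $1<q<n$, as is the converse of their finiteness theorem. The examples are bounded domains in $\C^n$ when $q\leq n-2$, and domains in $\PP^n$ when $q=n-1$. Each is obtained by removing a family of linear subspaces parametrized by a solenoid. The Richberg technique, applied in a convex subequation contained in the non-convex one, supplies exhaustion functions at each finite stage of the construction. In the limit an obstruction appears in integral homology, and we prove that coherent sheaves do not detect it.
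\end{quote}

\bigskip
\centerline{\bf Table of Contents}
\medskip

\hskip1in 1. Introduction.

\hskip1in 2. The Proof of the Vanishing Theorem.

\hskip1in 3. Verifying the Handle Property.

\hskip1in 4. The Proof of the Main Theorem.

\hskip1in 5. A Complement -- Exhaustions with Corners.

\head{1. Introduction.}

Our aim is to decide in which degrees the vanishing theorem of Andreotti and Grauert [2] has a converse. The exhaustion functions needed for this are built with the technique of Richberg [19], in the form given to it for convex subequations by Harvey, Lawson and Pli\'s [11].

Complex manifolds are assumed to be second countable and of pure dimension. The Levi form of a smooth function $u$ is denoted by $Lu$. On an $n$-manifold, $u$ is called {\bf $q$-convex} if $Lu$ has at least $n-q+1$ positive eigenvalues at each point. This property passes to complex submanifolds.

\st{Definition 1.1.} Let $Y$ be a complex manifold.

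\noindent (a) $Y$ is {\bf $q$-complete} if it has a $q$-convex exhaustion function. It is a {\bf $q$-convex manifold} if it has a smooth exhaustion function which is $q$-convex outside a compact set.

\noindent (b) $Y$ is {\bf cohomologically $q$-complete} if $H^i(Y,\cF)=0$ for all $i\geq q$ and all coherent analytic sheaves $\cF$ on $Y$.

\medskip

By [2], a $q$-complete manifold is cohomologically $q$-complete, and on a $q$-convex manifold the groups in (b) are finite dimensional. The question whether these implications can be reversed is known as the {\sl Andreotti--Grauert problem}, or conjecture (see the survey [5]).

The first implication can be reversed when $q=1$, by the cohomological characterization of Stein manifolds. It can also be reversed when $q=n$, because connected non-compact $n$-manifolds are $n$-complete (Greene and Wu [10]; see Ohsawa [14] for spaces). Eastwood and Vigna Suria [9] proved the converse for all $q$ for domains with $C^2$ boundary in a Stein manifold. In the negative direction, Ottem [15] disproved the analogous statement for partially positive line bundles on projective manifolds. Counterexamples to the problem itself have been announced by Alaoui [1] for special pairs $(n,q)$, among them $q=n-1$. We have not verified these and do not use them. Here all pairs $(n,q)$ are settled by one construction.

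Identify $\R^4$ with the algebra $\HH$ of complex matrices $x=\left(\begin{smallmatrix} a&-\bar b\\ b&\bar a\end{smallmatrix}\right)$, and let $S^4=\HH\cup\{\infty\}$. The Hopf map
$$
\pi:\C^4\setminus\{0\}\ \longrightarrow\ S^4
$$
sends $(v,w)\in\C^2\times\C^2$ to the unique $x\in\HH$ with $w=xv$ if $v\neq0$, and to $\infty$ if $v=0$. Its fibres are complex 2-planes with the origin removed.

Choose closed tubular neighborhoods $T_k\cong S^1\times \overline B{}^3$ of smooth circles in $S^4$, for $k\geq 1$, so that $T_{k+1}$ lies in $\Int T_k$ and winds twice around it. Set
$$
\Sigma\ =\ \bigcap_k T_k,\qquad N_k\ =\ S^4\setminus T_k,\qquad N\ =\ S^4\setminus\Sigma\ =\ \bigcup_kN_k .
$$
For thin tubes $\Sigma$ is the dyadic solenoid. After a rotation we have $\infty\in\Sigma$, so that $N\subset\R^4$. Smooth circles in $S^4$ are unknotted, and hence each $N_k$ is diffeomorphic to $S^2\times\R^2$. Finally, let
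$$
Z\ =\ \pi^{-1}(\Sigma)\cup\{0\}\ \subset\ \C^4 .
$$
This closed set is a union of 2-planes. Its projectivization $\PP(Z)\subset\PP^3$ is a compact union of disjoint lines.

\st{THEOREM 1.2. (Main Theorem)} {\sl Let $1<q<n$. Define a domain $D$ as follows.

\smallskip
{\rm (a)} If $q\leq n-2$, write $\C^n=\C^4\times\C^{q-2}\times\C^{n-q-2}$ and set
$$
D\ =\ \{z\in\C^n:|z|<1\}\ \setminus\ \bigl(Z\times\{0\}\times\C^{n-q-2}\bigr).
$$

{\rm (b)} If $q=n-1$, embed $\PP^3$ linearly in $\PP^n$ and set $D=\PP^n\setminus\PP(Z)$.

\smallskip\noindent
Then $D$ is cohomologically $q$-complete. However, $D$ is not $q$-complete, nor even a $q$-convex manifold.}

\medskip
Together with the two classical cases this gives the following.

\st{Corollary 1.3.} {\sl Let $1\leq q\leq n$. Cohomological $q$-completeness implies $q$-completeness for all complex $n$-manifolds if and only if $q=1$ or $q=n$.}

\medskip

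The negative half of Theorem 1.2 comes from Morse theory. Most of the work lies in proving the vanishing for {\sl all} coherent sheaves on $D$, including those which do not extend across the boundary. We isolate the hypothesis under which this can be done.

\st{Definition 1.4.} An open subset $Y$ of a complex manifold $Y'$ is {\bf 2-Runge} in $Y'$ if for each compact $K\subset Y$ there is a 2-convex exhaustion function $\psi$ on $Y'$ with $K\subset\{\psi<0\}$ and $\{\psi\leq0\}\subset Y$.

A continuous map $p:Y\to N$ from a complex manifold has the {\bf handle property} if the following hold for open sets $U,U'\subset N$.

\smallskip
(H1) If $U$ is diffeomorphic to $\R^4$ or to $S^2\times\R^2$, then $p^{-1}(U)$ is 2-complete.

(H2) If $U\subset U'$ are both diffeomorphic to $\R^4$, then $p^{-1}(U)$ is 2-Runge in $p^{-1}(U')$.

\st{THEOREM 1.5. (Vanishing)} {\sl If $p:Y\to N$ has the handle property, then $Y$ is cohomologically 2-complete.}

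\medskip
For an open set $U\subset\R^4$ write $\Omega_U=\pi^{-1}(U)\subset\C^4$. In particular, $\Omega_N=\C^4\setminus Z$.

\st{THEOREM 1.6. (Patching)} {\sl Let $S$ be a Stein manifold.

\smallskip
{\rm (a)} If an open set $U\subset\R^4$ has a Morse exhaustion function whose critical points all have index $\leq2$, then $\Omega_U\times S$ is 2-complete.

{\rm (b)} The map $\Omega_N\times S\to N$ induced by $\pi$ has the handle property.}

\st{Remark 1.7. (The Role of Convexity)} The condition of $q$-convexity is not a convex condition on 2-jets, and Diederich and Forn\ae ss [8] showed that a maximum of $q$-convex functions cannot in general be smoothed. But suppose that a complex subspace $E_y\subset T_yY$ of codimension $q-1$ is chosen at each point. Then
$$
F_E\ =\ \{J^2_yu\ :\ Lu\geq0\ \text{ on }E_y\}
$$
has convex fibres, and smooth $F_E$-strict functions, i.e., those with $Lu>0$ on $E$, are $q$-convex. As is brought out in [11], convexity and positivity of the fibres are what allow the regularized maximum to preserve subsolutions. We can therefore patch wherever the competing functions share one $E$. This is how critical points of index $\leq 2$ are crossed in Theorem 1.6.

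The passage from $N_k$ to $N_{k+1}$ is different. It multiplies a homology class by 2, which cannot be undone over $\Z$. In Section 2 we show that coherent cohomology feels this step only through a constant sheaf of complex vector spaces, where one can divide by 2.

\st{Remark 1.8. (Sources and Scope)} The homological restriction on $q$-complete manifolds goes back to Sorani [20]. The idea that integral homology may distinguish analytic from cohomological convexity is not new. It arises for the complement of the Veronese surface (cf.\ [4], [6]), and it is the basis of [15]. In both cases the obstruction is torsion, whereas here it is infinite divisibility. That the twistor lift of a real hypersurface in $\R^4$ has indefinite Levi form is known from LeBrun [13]. Lemma 2.5 is in the spirit of the propagation arguments of Kashiwara and Schapira [12].

For $q=n-1$ our example contains compact curves. We do not decide the problem for open subsets of $\C^n$ in that one degree.

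\head{2. The Proof of the Vanishing Theorem.}

Two classical results will be used. The groups $H^i(Y,\cF)$ carry their usual topology, as quotients of the Fr\'echet spaces of \v Cech cocycles of a countable Stein covering. It need not be Hausdorff.

\st{Theorem 2.1. (Andreotti--Grauert {\rm [2]; see [7, Ch.~IX, \S\S2, 4]})} {\sl Let $\cF$ be a coherent sheaf on a 2-complete manifold $Y'$. Then $H^i(Y',\cF)=0$ for $i\geq2$. If $Y$ is 2-Runge in $Y'$, then the restriction $H^1(Y',\cF)\to H^1(Y,\cF)$ has dense image.}

\st{Theorem 2.2. (Duality {\rm [18]; see [3, Ch.~VII]})} {\sl Let $\cF$ be a coherent sheaf on a complex $m$-manifold $Y$ with canonical sheaf $\omega$. The groups $\Ext^{j}_c(Y;\cF,\omega)$ have natural locally convex topologies for which the following hold.

\smallskip
{\rm (a)} The Yoneda product followed by the trace identifies the Hausdorff quotient of $\Ext_c^{m-i}(Y;\cF,\omega)$ with the continuous dual of $H^i(Y,\cF)$.

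{\rm (b)} $\Ext_c^{m-i+1}(Y;\cF,\omega)$ is Hausdorff if and only if $H^i(Y,\cF)$ is Hausdorff.}

\medskip
Under this pairing, extension by zero from an open subset is the transpose of restriction.

Now let $p:Y\to N$ have the handle property, let $m=\dim Y$, and fix a coherent sheaf $\cF$ on $Y$. Write $Y_U=p^{-1}(U)$. Choose an injective resolution $\omega\to\mathcal I^\bullet$ by $\cO_Y$-modules, and define a complex of sheaves of complex vector spaces on $N$ by
$$
\cM^j\ =\ p_!\,\mathcal Hom(\cF,\mathcal I^{\,m-3+j}).
$$
Here $p_!$ is the direct image with proper supports. The sheaves $\mathcal Hom(\cF,\mathcal I^j)$ are flabby, so the $\cM^j$ and their restrictions to locally closed sets are c-soft. Denote the cohomology sheaves of $\cM^\bullet$ by $\cH^j$. For a locally closed set $C\subset N$ put
$$
G^j(C)\ =\ H^j\bigl(\Gamma_c(C,\cM^\bullet|_C)\bigr).
$$
The following are standard properties of compactly supported cohomology (see [12, Ch.~II]).

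\st{Properties 2.3.} {\sl

{\rm (1)} If $U$ is open, then $G^j(U)=\Ext_c^{m-3+j}(Y_U;\cF,\omega)$.

{\rm (2)} If $C'$ is closed in $C$, there is an exact sequence
$$
\cdots\to G^j(C\setminus C')\to G^j(C)\to G^j(C')\to G^{j+1}(C\setminus C')\to\cdots .
$$

{\rm (3)} If $U_1,U_2$ are open, there is an exact sequence
$$
G^j(U_1)\oplus G^j(U_2)\to G^j(U_1\cup U_2)\to G^{j+1}(U_1\cap U_2).
$$

{\rm (4)} $\cH^j_x=G^j(\{x\})=\varinjlim G^j(K)$, the limit being over closed balls $K$ centered at $x$.

{\rm (5)} There is a spectral sequence $H^a_c(C,\cH^b)\Rightarrow G^{a+b}(C)$.}

\medskip
We first restate the handle property in terms of these groups.

\st{Lemma 2.4.} {\sl {\rm (a)} If an open set $U\subset N$ is diffeomorphic to $\R^4$ or $S^2\times\R^2$, then $G^j(U)=0$ for $j\leq1$, and $G^2(U)$ is the continuous dual of $H^1(Y_U,\cF)$.

{\rm (b)} If open sets $U\subset U'\subset N$ are both diffeomorphic to $\R^4$, then $G^j(U'\setminus U)=0$ for $j\leq1$.}

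\st{Proof.} By (H1) and Theorem 2.1 the groups $H^i(Y_U,\cF)$, $i\geq2$, are zero, and in particular Hausdorff. By Theorem 2.2, for $j\leq2$ the group $G^j(U)$ is therefore Hausdorff and is the dual of $H^{3-j}(Y_U,\cF)$. This gives (a).

For (b), Property (2) and part (a) show that for $j\leq 1$
$$
G^j(U'\setminus U)\ \cong\ \ker\bigl\{G^{j+1}(U)\to G^{j+1}(U')\bigr\}.
$$
If $j\leq 0$, then $G^{j+1}(U)=0$. If $j=1$, the map is the transpose of a restriction map which has dense image by (H2) and Theorem 2.1, so it is injective. \qed

\medskip
The next lemma is the main step. Nothing is assumed about the support or the depth of $\cF$.

\st{Lemma 2.5.} {\sl {\rm (a)} $\cH^j=0$ for $j<0$.

{\rm (b)} $\cH^0$ is locally constant.

{\rm (c)} For each locally closed $C\subset N$, the support of any section of $\cH^1|_C$ is open in $C$.}

\st{Proof.} Let $\theta_0,\theta_1$ be antipodal points of $S^3$.

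Let $B\subset N$ be an open ball centered at $x$. In polar coordinates $B\setminus\{x\}=S^3\times(0,1)$ is the union of the two sets $(S^3\setminus\{\theta_i\})\times(0,1)$. Each of them is diffeomorphic to $\R^4$, and their intersection is diffeomorphic to $S^2\times\R^2$. Hence $G^j(B\setminus\{x\})=0$ for $j\leq0$ by Property (3). The exact sequence $G^j(B)\to\cH^j_x\to G^{j+1}(B\setminus\{x\})$ now gives (a).

Next let $K,K'\subset N$ be closed round balls with $K\subset\Int K'$. We claim that
$$
G^j(K'\setminus K)\ =\ 0\qquad\text{for } j\leq1. \eqno{(2.1)}
$$
Use polar coordinates about the center of $K$ and reparametrize each ray affinely. For some $b>1$ this identifies an open subset of $N$ with $S^3\times(0,b)$, in such a way that $K'\setminus K=S^3\times(0,1]$. Choose a smooth function $s:S^3\to[0,1]$ with $s(\theta_0)=0$ and $s(\theta_1)=1$. Then $K'\setminus K$ is the disjoint union of the relatively closed set $C_0=\{0<t\leq s(\theta)\}$ and the set $C_1=\{s(\theta)<t\leq1\}$. Moreover,
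$$
\begin{aligned}
C_0\ &=\ \{\theta\neq\theta_0,\ 0<t<b\}\ \setminus\ \{\theta\neq\theta_0,\ s(\theta)<t<b\},\\
C_1\ &=\ \{\theta\neq\theta_1,\ s(\theta)<t<b\}\ \setminus\ \{\theta\neq\theta_1,\ 1<t<b\}.
\end{aligned}
$$
The four sets on the right are open and diffeomorphic to $\R^4$. Thus (2.1) follows from Lemma 2.4(b) and Property (2).

By (2.1), the map $G^j(K')\to G^j(K)$ is bijective for $j=0$ and injective for $j=1$. Let $K$ shrink to a point. We find that for {\sl every} $x\in\Int K'$,
$$
G^0(K')\to\cH^0_x\ \text{ is bijective},\qquad G^1(K')\to\cH^1_x\ \text{ is injective}. \eqno{(2.2)}
$$
The first statement says that $\cH^0$ is constant on $\Int K'$, which proves (b).

For (c), consider a section of $\cH^1|_C$ whose germ at $x\in C$ is non-zero. By Property (4) it is induced, on a neighborhood of $x$ in $C$, by a class in $G^1(K')$ for some ball $K'$ centered at $x$. This class is non-zero, so by (2.2) its germ is non-zero at all points of $\Int K'$. \qed

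\st{Lemma 2.6.} {\sl The restriction $H^1(Y_{N_{k+1}},\cF)\to H^1(Y_{N_k},\cF)$ has dense image.}

\st{Proof.} By Lemma 2.4(a) and the Hahn--Banach Theorem, we must show that $G^2(N_k)\to G^2(N_{k+1})$ is injective. By Property (2) it is enough to show that $G^1(W)=0$, where
$$
W\ =\ N_{k+1}\setminus N_k\ =\ T_k\setminus T_{k+1}.
$$
Property (5) and Lemma 2.5(a) give an exact sequence
$$
H^1_c(W,\cH^0)\ \longrightarrow\ G^1(W)\ \longrightarrow\ H^0_c(W,\cH^1).
$$

By Lemma 2.5(c), the support of an element of the right-hand group is compact and open in $W$. It is then closed and open in the connected space $T_k$, and it misses $T_{k+1}$. Hence it is empty, and the right-hand group is zero.

Since $N_{k+1}$ is connected and simply connected, Lemma 2.5(b) shows that $\cH^0$ is constant on $N_{k+1}\supset W$. Its stalk is a complex vector space $V$, possibly of infinite dimension. Both tubes are connected, so the left-hand group is
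$$
H^1(T_k,T_{k+1};V)\ =\ \ker\bigl\{H^1(T_k;V)\to H^1(T_{k+1};V)\bigr\}\ =\ \ker\bigl\{V\xrightarrow{\ 2\ }V\bigr\}.
$$
This is zero as well. \qed

\st{Proof of Theorem 1.5.} Choose a countable base for the topology of $Y$ consisting of relatively compact Stein open sets. Let $C^\bullet$ be its \v Cech complex with coefficients in $\cF$. Let $C_k^\bullet$ be the \v Cech complex of those members which lie in $Y_{N_k}$, and let $\mathcal Z^\bullet_k\subset C_k^\bullet$ be the cocycles. These complexes compute the cohomology of $Y$ and of $Y_{N_k}$. The restrictions $C^\bullet_{k+1}\to C^\bullet_k$ are surjective, and $C^\bullet=\varprojlim C^\bullet_k$.

Fix $i\geq2$. The image of $\mathcal Z^{i-1}_{k+1}\to\mathcal Z^{i-1}_k$ contains all coboundaries. For $i=2$ it is therefore dense, by Lemma 2.6. For $i\geq3$ it is all of $\mathcal Z_k^{i-1}$, because $Y_{N_k}$ is 2-complete.

Let $c\in C^i$ be a cocycle. Since $H^i(Y_{N_k},\cF)=0$, there are $b_k\in C_k^{i-1}$ with $\delta b_k=c$ in $C^i_k$. Then $b_{k+1}-b_k\in\mathcal Z^{i-1}_k$. By the Mittag-Leffler Theorem, $\varprojlim^1$ vanishes for a sequence of Fr\'echet spaces and continuous linear maps with dense image. Thus there are $a_k\in\mathcal Z_k^{i-1}$ with $b_{k+1}-b_k=a_{k+1}-a_k$ in $\mathcal Z_k^{i-1}$. The cochains $b_k-a_k$ are compatible, and they define $b\in C^{i-1}$ with $\delta b=c$. \qed

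\head{3. Verifying the Handle Property.}

This section contains the proof of Theorem 1.6. We work first in $\PP^3$, where the fibres over $\R^4$ are compact, and return to $\C^4$ at the end.

Let $M_\delta(t_1,t_2)$ be the regularized maximum of [11, \S2], with both parameters equal to $\delta>0$. It is smooth, convex and non-decreasing in each variable, and its two partial derivatives add up to 1. It satisfies $M_\delta\geq\max$, with equality where $|t_1-t_2|\geq2\delta$. The following is the case $F=F_E$ of the patching lemma in [11]. It is a pointwise statement, so $E$ is not required to be continuous.

\st{Lemma 3.1.} {\sl If $u_1$ and $u_2$ are smooth and $F_E$-strict, then so is $M_\delta(u_1,u_2)$.}

\st{Proof.} By the chain rule and the convexity of $M_\delta$,
$$
L\,M_\delta(u_1,u_2)\ \geq\ \frac{\partial M_\delta}{\partial t_1}\,Lu_1+\frac{\partial M_\delta}{\partial t_2}\,Lu_2 .
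$$
The right side is a convex combination of forms which are positive definite on $E$. \qed

\bigskip
\centerline{\bf The Local Functions.}
\medskip

For $U\subset\R^4$ let $X_U\subset\PP^3$ be the image of $\pi^{-1}(U)$. The Hopf map induces a proper map $X_U\to U$, again denoted by $\pi$. There is also a holomorphic map $X_{\R^4}\to\PP^1$ given by $[v,w]\mapsto[v]$. We use these two maps to regard functions on $U$ and on $\PP^1$ as functions on $X_U$.

\st{Definition 3.2.} A smooth function $u$ on a complex 3-manifold is {\bf almost 2-convex} at a point if $Lu+C|\partial u|^2$ has at least two positive eigenvalues there for some $C>0$. Equivalently, $e^{Cu}$ is 2-convex at that point.

\medskip
For fixed $C$ this condition is open, and it persists when $C$ increases. So on a compact set one constant $C$ suffices. We note the following criterion.
$$
\begin{gathered}
\text{If $\partial u\neq0$ and $Lu(\zeta)>0$ for some $\zeta\in\ker\partial u$,}\\
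\text{then $u$ is almost 2-convex at the point.}
\end{gathered}
\eqno{(3.1)}
$$
Indeed, if $\partial u(\zeta')=1$, then $Lu+C|\partial u|^2$ is positive definite on the span of $\zeta$ and $\zeta'$ for large $C$.

Let $\langle\cdot,\cdot\rangle$ be the hermitian product on $\C^2$, linear in the first variable, and let $j(v_1,v_2)=(-\bar v_2,\bar v_1)$. The map $j$ is antilinear, satisfies $j^2=-1$, and commutes with every $x\in\HH$. For a unit vector $v$, the pair $v,jv$ is a unitary basis, and $\xi\mapsto\xi v$ is a real isometry of $\HH$ onto $\C^2$.

Fix a point $[v,w]$ with $|v|=1$ and $w=xv$. We label tangent vectors at this point by pairs $(\mu,\eta)\in\C\times\C^2$, using the holomorphic curves
$$
t\ \longmapsto\ [\,v+t\mu\, jv,\ \ w+t(\eta+\mu\,xjv)\,]. \eqno{(3.2)}
$$
For a smooth real function $f$ near $x$, put $g=\nabla f(x)\in\HH$ and
$$
Q(\eta)\ =\ \tfrac14\bigl\{\Hess_xf(\xi,\xi)+\Hess_xf(\xi',\xi')\bigr\},\qquad\text{where }\ \xi v=\eta,\ \ \xi'v=i\eta .
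$$
Thus $Q=Q^f_{x,v}$ is the Levi form of $f$ for the constant complex structure on $\HH$ induced by $\xi\mapsto\xi v$. That structure depends only on $[v]$. For every $v$ we have
$$
\operatorname{trace}Q\ =\ \tfrac14\,\Delta f(x). \eqno{(3.3)}
$$

\st{Lemma 3.3.} {\sl Let $h$ be a smooth real function on $\PP^1$. The function $u=f+h$ is almost 2-convex at $[v,w]$ in each of the following cases.

\smallskip
{\rm (i)} $h\equiv0$ and $g\neq0$.

{\rm (ii)} $Q$ is positive definite.

{\rm (iii)} $\Delta f(x)>0$, and $h$ is strictly subharmonic at $[v]$.}

\st{Proof.} Write the curve (3.2) as $[v(t),w(t)]$, and let $x(t)\in\HH$ be its image, so that $x(t)v(t)=w(t)$. Differentiating at $t=0$ shows that the derivatives of $x(t)$ in the real and imaginary directions are $\xi$ and $\xi'$. Hence $x_{\bar t}=\frac12(\xi+i\xi')$ as a complex matrix, and
$$
x_{\bar t}\,jv\ =\ \tfrac12\bigl(j\eta+i\,j(i\eta)\bigr)\ =\ j\eta .
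$$
Applying $\partial_t\partial_{\bar t}$ to $x(t)v(t)=w(t)$ gives $x_{t\bar t}\,v=-\mu\,x_{\bar t}\,jv=-\mu\,j\eta$. Note that $x_{t\bar t}\in\HH$, since $\partial_t\partial_{\bar t}$ is a real operator. The chain rule now yields
$$
\partial u\ =\ \tfrac12\langle\eta,gv\rangle+\sigma\mu,\qquad
Lu\ =\ Q(\eta)-\re\langle\mu\,j\eta,gv\rangle+\kappa|\mu|^2,
$$
where $\partial h=\sigma\mu$ and $Lh=\kappa|\mu|^2$. If $g\neq0$, set $e=gv/|g|$ and write $\eta=\eta_1e+\eta_2\,je$. Then $j\eta=\bar\eta_1\,je-\bar\eta_2\,e$, and the formulas become
$$
\partial u\ =\ \tfrac12|g|\,\eta_1+\sigma\mu,\qquad
Lu\ =\ Q(\eta)+|g|\re(\mu\bar\eta_2)+\kappa|\mu|^2. \eqno{(3.4)}
$$

In case (i), apply (3.1) to the vector with $\eta=je$ and $\mu$ large and positive. In case (ii), $Lu$ is positive definite on the plane $\mu=0$.

In case (iii) we have $\kappa>0$ and, by (3.3), $\operatorname{trace}Q>0$. If $g=0$, then $Lu=Q(\eta)+\kappa|\mu|^2$ has at least two positive eigenvalues. If $g\neq0$, then $\partial u\neq 0$, and one of $Q(je)$, $Q(e)$ is positive. If $Q(je)>0$, apply (3.1) to $(\mu,\eta)=(0,je)$. If $Q(e)>0$, apply it to $(\mu,\eta)=(1,-2\sigma e/|g|)$. \qed

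\bigskip
\centerline{\bf Patching Across the Critical Points.}

\st{Proposition 3.4.} {\sl Suppose that $U\subset\R^4$ has a Morse exhaustion function $f$ with all indices $\leq2$. Then $X_U$ has a smooth exhaustion function $\varphi$ which is almost 2-convex everywhere. If all indices are $0$, one can take $\varphi=f$.}

\st{Proof.} By Lemma 3.3(i), $f$ is almost 2-convex except over its critical points. Over a critical point of index 0, case (ii) applies. This proves the last assertion.

In general, fix a unit vector $v_0$, and let $x_1+iy_1$, $x_2+iy_2$ be linear coordinates for the corresponding complex structure on $\HH$. An orientation-preserving real linear map transforms any non-degenerate quadratic form of index $\leq2$ into one of the forms
$$
2x_1^2\pm y_1^2+2x_2^2\pm y_2^2 ,
$$
all of which are strictly plurisubharmonic. Each element of $GL^+(4,\R)$ is the derivative at a given point of a diffeomorphism which fixes that point and is supported in an arbitrarily small ball. Composing $f$ with such diffeomorphisms, we may assume that $Q^f_{a,v_0}>0$ at every critical point $a$.

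Choose a locally finite family of disjoint closed balls in $U$, one centered at each critical point. We shall modify $f$ over each ball separately. Let $B$ be the ball about $a$, and let $B'$ be the concentric closed ball of half the radius. If $B$ is small enough, there is a closed disk $I\subset\PP^1$ about $[v_0]$ such that
$$
Q^f_{x,v}\ >\ 0\qquad\text{for all } x\in B\ \text{ and }\ [v]\in I. \eqno{(3.5)}
$$
Choose a smooth function $h:\PP^1\to[0,1]$ which is strictly subharmonic outside $I$. Choose $\rho\in C^\infty(\R^4)$ with $\rho=1$ on $B'$ and $\rho=-2$ near $\partial B$. The local function is
$$
u_\epsilon\ =\ f+\epsilon\rho+\epsilon h .
$$
It satisfies the two inequalities of the Richberg technique (cf.\ [11, Def.~1.1]):
$$
{\rm (A)}\ \ u_\epsilon\geq f+\epsilon\ \text{ over } B',\qquad\quad
{\rm (B)}\ \ u_\epsilon\leq f-\epsilon\ \text{ over a neighborhood of }\partial B .
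$$

For small $\epsilon>0$, (3.5) holds with $f+\epsilon\rho$ in place of $f$. Then $\Delta(f+\epsilon\rho)>0$ on $B$ by (3.3). Hence $u_\epsilon$ is almost 2-convex at every point over $B$: use Lemma 3.3(ii) if $[v]\in I$, and Lemma 3.3(iii) otherwise.

Let $R\subset X_U$ be the compact set lying over $B\setminus\Int B'$. There are no critical points of $f$ in this shell, so $e^{Cf}$ is 2-convex on $R$ for some $C>0$. At each $y\in R$, let $E_y$ be a plane spanned by eigenvectors for the two largest eigenvalues of $L(e^{Cf})$ with respect to the Fubini--Study metric. The second largest eigenvalue is continuous, so it has a positive minimum on $R$. Consequently $e^{Cf}$ and $e^{Cu_\epsilon}$ are both $F_E$-strict on $R$ when $\epsilon$ is small. Fix such an $\epsilon$, and define
$$
\varphi\ =\ \frac1C\,\log M_\delta\bigl(e^{Cf},e^{Cu_\epsilon}\bigr)\qquad\text{over } B .
$$

By Lemma 3.1, $e^{C\varphi}$ is $F_E$-strict on $R$, so $\varphi$ is almost 2-convex there. If $\delta$ is small, (A) gives $\varphi=u_\epsilon$ over $B'$, and (B) gives $\varphi=f$ near the set over $\partial B$. Put $\varphi=f$ outside the balls. Then $\varphi$ is smooth and almost 2-convex on $X_U$. It is an exhaustion because $\varphi\geq f$. \qed

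\bigskip
\centerline{\bf Passing to the Cone.}

\st{Lemma 3.5.} {\sl Let $\varphi$ be an almost 2-convex exhaustion function on $X_U$, let $S$ be a Stein manifold, and regard $\varphi$ as a function on $\Omega_U\times S$. For each $a\in\R$ and each compact set $K\subset\{\varphi<a\}$ in $\Omega_U\times S$, there is a 2-convex exhaustion function $\psi$ on $\Omega_U\times S$ with
$$
K\subset\{\psi<0\}\qquad\text{and}\qquad\{\psi\leq0\}\subset\{\varphi<a\}.
$$}

\st{Proof.} Let $\tau=\log|z|^2$ on $\C^4\setminus\{0\}$. Normalize the Fubini--Study metric so that it pulls back to $L\tau$. We may assume $\varphi\geq0$. For each integer $k\geq1$ there are $C_k,c_k>0$ such that the second largest eigenvalue of $L\varphi+C_k|\partial\varphi|^2$ is at least $c_k$ on $\{\varphi\leq k\}\subset X_U$. Choose a smooth strictly increasing function $\chi$ on $\R$ with
$$
\chi''\geq C_k\chi'\qquad\text{and}\qquad\chi'>\max\{1,1/c_k\}\qquad\text{on }[k-1,k].
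$$
Then $\Phi=\chi\circ\varphi$ is an exhaustion of $X_U$. At each point there is a complex 2-plane on which $L\Phi$ is strictly larger than the metric. Let $E$ be the field of hyperplanes on $\Omega_U\times S$ obtained by taking the inverse images of these planes.

The Levi forms of $\Phi$, $\Phi+\tau$ and $\Phi-\tau$ are $\geq0$ on $E$. They are positive on those vectors of $E$ whose image in $TX_U$ is non-zero. Let $\beta\geq0$ be a smooth strictly plurisubharmonic exhaustion of $S$, and set
$$
\psi_0\ =\ e^{\Phi+\tau}+e^{\Phi-\tau}+\beta .
$$
A vector with zero image in $TX_U$ has the form $(\lambda z,\zeta)$, with $\lambda\in\C$ and $\zeta\in TS$. On such a vector
$$
L\psi_0\ =\ (e^{\Phi+\tau}+e^{\Phi-\tau})|\lambda|^2+L\beta(\zeta).
$$
Therefore $\psi_0$ is $F_E$-strict. It is a positive exhaustion of $\Omega_U\times S$, since $\psi_0\geq e^{\Phi+|\tau|}+\beta$. For small $\epsilon>0$ the function $\psi=\Phi-\chi(a)+\epsilon\psi_0$ has all the required properties. \qed

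\st{Proof of Theorem 1.6.} Part (a) follows from Proposition 3.4 and Lemma 3.5. It implies (H1), because $\R^4$ and $S^2\times\R^2$ have Morse exhaustions with indices in $\{0,2\}$.

To check (H2), let $U\subset U'$ be diffeomorphic to $\R^4$, and let $K\subset\Omega_U\times S$ be compact. The image of $K$ in $U$ lies in the interior of a smoothly embedded closed ball $B\subset U$. By the disk theorem [16] there is a diffeomorphism $\Theta:U'\to\R^4$ taking $B$ onto the closed unit ball. The function $f=|\Theta|^2$ is a Morse exhaustion of $U'$ whose only critical point has index 0. By Proposition 3.4 we may apply Lemma 3.5 on $U'$ with $\varphi=f$ and $a=1$. This gives the function required in Definition 1.4. \qed

\head{4. The Proof of the Main Theorem.}

By Theorems 1.5 and 1.6,
$$
\Omega_N\times S\ \text{ is cohomologically 2-complete for every Stein manifold } S. \eqno{(4.1)}
$$
The other degrees are reached by a covering argument. For $2\leq q\leq n-2$ write $A=Z\times\{0\}\times\C^{n-q-2}\subset\C^n$.

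\st{Proposition 4.1.} {\sl For every Stein open set $O\subset\C^n$, the set $O\setminus A$ is cohomologically $q$-complete.}

\st{Proof.} Cover $O\setminus A$ by the $q-1$ open sets
$$
V_0=O\cap(\Omega_N\times\C^{n-4}),\qquad V_i=O\cap\{z_{4+i}\neq0\}\quad(1\leq i\leq q-2).
$$
An intersection of these sets which does not involve $V_0$ is Stein. One which does involve $V_0$ has the form $S\cap(\Omega_N\times\C^{n-4})$, with $S\subset\C^n$ open and Stein. The map $z\mapsto((z_1,\dots,z_4),z)$ embeds it as a closed submanifold of $\Omega_N\times S$. Coherent sheaves extend by zero from closed submanifolds, so by (4.1) every intersection is cohomologically 2-complete.

In the Mayer--Vietoris spectral sequence of this covering, the term $E_1^{a,b}$ is thus zero unless $a\leq q-2$ and $b\leq1$. Hence there is no cohomology in degrees $\geq q$. \qed

\medskip
We now turn to the obstruction. The first lemma is the standard Morse-theoretic restriction (cf.\ [20]).

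\st{Lemma 4.2.} {\sl If $Y$ is a $q$-convex manifold of dimension $l\geq q$, then $H_{l+q-1}(Y;\Z)$ has no subgroup isomorphic to $\Z[\frac12]$.}

\st{Proof.} After a small perturbation in the fine $C^2$ topology, the exhaustion is a Morse function and is still $q$-convex outside a compact set. Consider a critical point where it is $q$-convex, and a complex subspace $E$ of dimension $l-q+1$ on which its Levi form is positive. If the real Hessian is negative definite on a real subspace $P$, then $P\cap E$ contains no complex line. Hence
$$
\dim_\R P\ \leq\ (l-q+1)+2(q-1)\ =\ l+q-1 .
$$
So $Y$ has the homotopy type of a CW complex with only finitely many cells of dimension $\geq l+q$. In degree $l+q-1$ the cellular cycles form a free abelian group. The boundaries are finitely generated, so they lie in a finitely generated direct summand. The homology group is therefore the sum of a free group and a finite group, and such a group does not contain $\Z[\frac12]$. \qed

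\st{Lemma 4.3.} {\sl For $l\geq4$, the group $H_{2l-3}(S^{2l-1}\setminus(Z\times\{0\});\Z)$ contains $\Z[\frac12]$. For $n\geq3$, so does $H_{2n-2}(\PP^n\setminus\PP(Z);\Z)$.}

\st{Proof.} Let $(M,\Lambda)$ be either $(S^{2l-1},Z\cap S^7)$ or $(\PP^n,\PP(Z))$, and let $d=\dim_\R M$. The Hopf map induces fibre bundles $S^7\to S^4$ and $\PP^3\to S^4$, with fibres $S^3$ and $S^2$. The set $\Lambda$ is the intersection of the inverse images $\Lambda_k$ of the tubes $T_k$. The fibres are simply connected, so $H^1(\Lambda_k;\Z)=H^1(T_k;\Z)=\Z$. By the continuity of \v Cech cohomology,
$$
\check H^1(\Lambda;\Z)\ =\ \varinjlim\bigl(\Z\xrightarrow{\,2\,}\Z\xrightarrow{\,2\,}\cdots\bigr)\ =\ \Z[\tfrac12].
$$
Since $H^1(M;\Z)=0$, this group injects into $\check H^2(M,\Lambda;\Z)$. By Alexander--Lefschetz duality the latter is $H_{d-2}(M\setminus\Lambda;\Z)$. \qed

\st{Proof of Theorem 1.2(a).} Proposition 4.1, with $O$ the unit ball, shows that $D$ is cohomologically $q$-complete. Put $l=q+2$. If $D$ were a $q$-convex manifold, so would be its closed submanifold $D\cap(\C^l\times\{0\})$. This submanifold is homotopy equivalent to $S^{2l-1}\setminus(Z\times\{0\})$. Since $l+q-1=2l-3$, Lemmas 4.2 and 4.3 give a contradiction. \qed

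\st{Proof of Theorem 1.2(b).} Here $n+q-1=2n-2$, so $D$ is not a $q$-convex manifold, by the same two lemmas.

Consider the $\C^*$-bundle
$$
r:\ \widehat D=\C^{n+1}\setminus(Z\times\{0\})\ \longrightarrow\ D .
$$
Since $q=(n+1)-2$, Proposition 4.1 shows that $\widehat D$ is cohomologically $q$-complete. Let $\cF$ be coherent on $D$. By Cartan's Theorem B the higher direct images under $r$ of coherent sheaves vanish. In particular
$$
H^i(D,r_*r^*\cF)\ =\ H^i(\widehat D,r^*\cF)\ =\ 0\qquad\text{for } i\geq q .
$$
It also follows that $r_*r^*$ is right exact on coherent sheaves. Using local presentations of $\cF$ we get $r_*r^*\cF=\cF\otimes_{\cO_D}r_*\cO_{\widehat D}$. Averaging over the circle action gives an $\cO_D$-linear left inverse to $\cO_D\to r_*\cO_{\widehat D}$. Hence $\cF$ is a direct summand of $r_*r^*\cF$, and $H^i(D,\cF)=0$ for $i\geq q$. \qed

\head{5. A Complement -- Exhaustions with Corners.}

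Following [8], a manifold is {\bf $q$-complete with corners} if it has an exhaustion function which is locally the maximum of finitely many $q$-convex functions. One might hope to rescue the converse of the Andreotti--Grauert Theorem by adding this hypothesis, so that coherent cohomology would be the only obstruction to finding a smooth exhaustion. The same examples rule this out. The argument is Richberg's patching with the ordinary maximum (cf.\ [17] and [11, \S5]).

\st{Proposition 5.1.} {\sl The domains $D$ of Theorem 1.2 are $q$-complete with corners.}

\st{Proof.} In case (a) the removed set is a union of linear subspaces $P_a\subset\C^n$, $a\in\Sigma$, of codimension $q$. In case (b) it is the projectivization of such a union in $\C^{n+1}$. Define on $D$, in the two cases respectively,
$$
u_a\ =\ \frac1{1-|z|^2}-\log\dist(z,P_a),\qquad\quad u_a\ =\ \log|z|-\log\dist(z,P_a).
$$
On the subspace $P_a+\C z$ the distance to $P_a$ is the modulus of a linear form. Hence $u_a$ is strictly plurisubharmonic on a submanifold of dimension $n-q+1$ through any given point, and so $u_a$ is $q$-convex. The function $u=\max_{a\in\Sigma}u_a$ is a continuous exhaustion of $D$.

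Given $y\in D$, choose $a$ with $u_a(y)=u(y)$. Choose a coordinate ball $B_y\subset\subset D$ about $y$ on which $|u-u(y)|<1$. Let $\rho$ be smooth, positive at $y$ and negative on $\partial B_y$. For small $\epsilon>0$ the function $v_y=u_a+\epsilon\rho$ is $q$-convex near $\overline B_y$, and
$$
{\rm (A)}\ \ v_y>u\ \text{ on an open set } V_y \text{ with } y\in V_y\subset B_y,\qquad{\rm (B)}\ \ v_y<u\ \text{ on }\partial B_y .
$$
Cover each compact set $\{k\leq u\leq k+1\}$, $k\in\Z$, by finitely many $V_y$ with $y$ in that set. The corresponding balls form a locally finite family. Using only these points $y$, put
$$
w(z)\ =\ \max\{v_y(z):z\in B_y\}.
$$
By (A) we have $w>u$. By (A) and (B), the function $v_y$ does not contribute to the maximum near a point of $\partial B_y$. So $w$ is an exhaustion which is locally the maximum of finitely many $q$-convex functions. \qed

\vskip .3in
\centerline{\Large References}
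\medskip

\begin{itemize}
\item[{[1]}] Y. Alaoui, {\sl A counter-example to the Andreotti--Grauert conjecture}, arXiv preprint.

\item[{[2]}] A. Andreotti and H. Grauert, {\sl Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France {\bf 90} (1962), 193--259.

\item[{[3]}] C. B\u anic\u a and O. St\u an\u a\c sil\u a, {\sl Algebraic Methods in the Global Theory of Complex Spaces}, Wiley, 1976.

\item[{[4]}] W. Barth, {\sl Der Abstand von einer algebraischen Mannigfaltigkeit im komplex-projektiven Raum}, Math. Ann. {\bf 187} (1970), 150--162.

\item[{[5]}] M. Col\c toiu, {\sl $q$-convexity. A survey}, in Complex Analysis and Geometry (Trento, 1995), Pitman Res. Notes Math. {\bf 366}, Longman, 1997.

\item[{[6]}] M. Col\c toiu, {\sl The Levi problem on Stein spaces with singularities. A survey}, arXiv:0905.2343.

\item[{[7]}] J.-P. Demailly, {\sl Complex Analytic and Differential Geometry}, online book, Institut Fourier, Grenoble.

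\item[{[8]}] K. Diederich and J. E. Forn\ae ss, {\sl Smoothing $q$-convex functions and vanishing theorems}, Invent. Math. {\bf 82} (1985), 291--305.

\item[{[9]}] M. G. Eastwood and G. Vigna Suria, {\sl Cohomologically complete and pseudoconvex domains}, Comment. Math. Helv. {\bf 55} (1980), 413--426.

\item[{[10]}] R. E. Greene and H. Wu, {\sl Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier {\bf 25} (1975), 215--235.

\item[{[11]}] F. R. Harvey, H. B. Lawson, Jr. and S. Pli\'s, {\sl The Richberg technique for subsolutions}, arXiv preprint, May 2020.

\item[{[12]}] M. Kashiwara and P. Schapira, {\sl Sheaves on Manifolds}, Grundlehren Math. Wiss. {\bf 292}, Springer, 1990.

\item[{[13]}] C. LeBrun, {\sl Twistor CR manifolds and three-dimensional conformal geometry}, Trans. Amer. Math. Soc. {\bf 284} (1984), 601--616.

\item[{[14]}] T. Ohsawa, {\sl Completeness of noncompact analytic spaces}, Publ. Res. Inst. Math. Sci. {\bf 20} (1984), 683--692.

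\item[{[15]}] J. C. Ottem, {\sl Ample subvarieties and $q$-ample line bundles}, Adv. Math. {\bf 229} (2012), 2868--2887.

\item[{[16]}] R. S. Palais, {\sl Extending diffeomorphisms}, Proc. Amer. Math. Soc. {\bf 11} (1960), 274--277.

\item[{[17]}] M. Peternell, {\sl Continuous $q$-convex exhaustion functions}, Invent. Math. {\bf 85} (1986), 249--262.

\item[{[18]}] J.-P. Ramis and G. Ruget, {\sl Complexe dualisant et th\'eor\`emes de dualit\'e en g\'eom\'etrie analytique complexe}, Publ. Math. IH\'ES {\bf 38} (1970), 77--91.

\item[{[19]}] R. Richberg, {\sl Stetige streng pseudokonvexe Funktionen}, Math. Ann. {\bf 175} (1968), 257--286.

\item[{[20]}] G. Sorani, {\sl Omologia degli spazi $q$-pseudoconvessi}, Ann. Scuola Norm. Sup. Pisa (3) {\bf 16} (1962), 299--304.
\end{itemize}

\end{document}
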